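\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Locally compact groups with few conjugacy classes]{Locally compact groups in which every non-trivial conjugacy class is dense, and locally compact groups with finitely many classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sleq}{\leqslant}
\newcommand{\sgeq}{\geqslant}
\newcommand{\grp}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{claim}{Claim}

\begin{document}

\begin{abstract}
Higman, Neumann, and Neumann built infinite discrete groups with two conjugacy classes. Wesolek showed that no non-trivial locally compact second countable group has a comeagre class, so these groups have no literal non-discrete second countable analogue. We show that they have a dynamical one. For each prime $p>2^{48}$, there is a non-discrete locally compact second countable group in which every non-trivial conjugacy class is dense, every conjugation invariant Radon measure off the identity is a multiple of Haar measure, and the invariant distributions form a space of dimension $p$. Dropping second countability, we obtain non-discrete metrizable locally compact simple groups with exactly $k$ conjugacy classes, for every $k\sgeq 3$.
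\end{abstract}

\maketitle

\section{Introduction}
How close to transitive can the conjugation action of a non-discrete locally compact group on its non-trivial elements be? In a discrete group the action can be transitive, by a classical construction of G. Higman, B.H. Neumann, and H. Neumann \cite{HNN49}. The known results for non-discrete groups are mostly negative. P. Wesolek \cite{W16}, answering a question of A. Kechris and C. Rosendal \cite{KR07}, showed that no non-trivial locally compact second countable group has a comeagre class. A. Jaikin-Zapirain and N. Nikolov \cite{JN19} showed that an infinite compact group has uncountably many classes. In the other direction, E. Akin, E. Glasner, and B. Weiss \cite{AGW08} found a locally compact group in which \emph{some} class is dense. That group has many closed invariant sets, for instance the solution sets of the equations $x^n=1$.

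Our main theorem says that the action can be minimal and uniquely ergodic. An \emph{invariant distribution} on a totally disconnected locally compact group is a conjugation invariant linear functional on the locally constant, compactly supported complex functions. For a discrete group these are just the class functions, so their dimension generalizes the number of conjugacy classes.

\begin{thm}\label{main}
Suppose $p>2^{48}$ is prime and $\Gamma_0$ is a countable group of exponent $p$. Then $\Gamma_0$ is a discrete subgroup of a non-discrete totally disconnected locally compact second countable group $G$ of exponent $p$ with the following properties:
\begin{enumerate}
\item Every non-trivial conjugacy class of $G$ is dense.
\item Every conjugation invariant Radon measure on $G\setminus\{1\}$ is a multiple of the Haar measure.
\item The space of invariant distributions on $G$ has dimension $p$.
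\end{enumerate}
\end{thm}

The construction uses infinite Burnside groups. The next result shows that something of the kind is unavoidable.

\begin{thm}\label{necessary}
Suppose $G$ is a non-discrete locally compact group in which every non-trivial conjugacy class is dense. Then $G$ is totally disconnected, and there is a prime $p$ for which the following hold:
\begin{enumerate}
\item Every compact open subgroup is pro-$p$, and every element lies in one.
\item $G$ is torsion-free or has exponent $p$. The second case holds if every compactly generated open subgroup has a basis at $1$ of open normal subgroups.
\item Some compactly generated open subgroup of $G$ is non-compact. If $G$ has exponent $p$, then $G$ has an infinite finitely generated subgroup.
\end{enumerate}
\end{thm}

Once second countability is weakened to metrizability, the number of classes can be finite in the ordinary sense. The theorem of Jaikin-Zapirain and Nikolov therefore fails for non-discrete locally compact groups.

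\begin{thm}\label{finite}
\leavevmode
\begin{enumerate}
\item For every $k\sgeq 3$, there is a non-discrete metrizable locally compact group with exactly $k$ conjugacy classes.
\item For every prime $p>2^{48}$, there is a non-discrete metrizable locally compact group of exponent $p$ with exactly $p$ conjugacy classes.
\end{enumerate}
In both cases, the group is abstractly simple, and its non-trivial classes are open.
\end{thm}

All of our examples have an abelian open subgroup. We finish by showing that among such groups Wesolek's theorem on dense classes holds without second countability, so the two phenomena above cannot occur together there.

\begin{thm}\label{meagre}
Suppose $G$ is a non-trivial metrizable totally disconnected locally compact group with an abelian open subgroup. Then every dense conjugacy class of $G$ is meagre.
\end{thm}

The one deep ingredient is S.V. Ivanov's theorem on HNN extensions of groups of large odd exponent \cite{Iv02}. Ivanov used it to embed groups of exponent $p$ into discrete groups with $p$ classes. Lemma~\ref{fusion} adapts his argument so as to keep a given subgroup central and to prescribe which elements become conjugate. Topologically simple groups with an abelian compact open subgroup were built earlier by G. Willis \cite{Wi07}, as increasing unions, and by P.-E. Caprace, A. Minasyan, and D. Osin \cite{CMO24}, using small cancellation over a central subgroup.

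We do not decide whether a group as in Theorem~\ref{main} can be compactly generated, nor whether an arbitrary non-trivial locally compact group can have a comeagre class; see Remarks~\ref{rmk dense} and \ref{rmk finite}.

\section{Preliminaries}
Topological groups are Hausdorff. We write t.d.l.c. for ``totally disconnected locally compact'' and t.d.l.c.s.c. when the group is also second countable. For an element $g$ and a subset $A$ of a group, $g^A:=\{aga^{-1}\;|\;a\in A\}$. A group \emph{has exponent $n$} if it satisfies the law $x^n=1$, and $H^n$ is the subgroup generated by the $n$-th powers in $H$. In a group of prime exponent $p$, we take powers with exponents in the field $\F_p$.

\subsection{T.d.l.c. groups}
We use van Dantzig's theorem without comment: the compact open subgroups of a t.d.l.c. group form a basis at $1$. Connected groups are handled by the following result.

\begin{thm}[Hofmann, see {\cite[Section 5]{W16}}]\label{hofmann}
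A connected locally compact group with a dense conjugacy class is trivial.
\end{thm}

Our examples are first built as abstract groups and then topologized as follows.

\begin{lem}\label{topology}
Let $U$ be an infinite profinite group with a decreasing basis $(U_n)_{n\in\N}$ at $1$ of open subgroups. Suppose $U$ is a subgroup of an abstract group $G$ and each element of $G$ centralizes some $U_n$. Then $G$ has a non-discrete metrizable t.d.l.c. group topology in which $U$, with its given topology, is a compact open subgroup. If $|G:U|$ is countable, this topology is second countable.
\end{lem}
\begin{proof}
For $g\in G$ and $n\in \N$, we have $gU_mg^{-1}=U_m\sleq U_n$ for all large $m$. The subgroups $U_n$ are therefore a basis at $1$ for a group topology on $G$. This topology is Hausdorff and first countable, hence metrizable. The cosets of $U$ partition $G$ into open copies of $U$, and the other assertions follow.
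\end{proof}

\subsection{HNN extensions}
Let $Q$ be a group and let $\rho_i:P_i\to P_i'$, for $i\in I$, be isomorphisms between subgroups of $Q$. The associated HNN extension is
\[
H:=\grp{Q,\ y_i\ (i\in I)\;|\; y_ixy_i^{-1}=\rho_i(x)\text{ for }i\in I\text{ and }x\in P_i}.
\]
A \emph{pinch} is a word $y_ixy_i^{-1}$ with $x\in P_i$ or a word $y_i^{-1}xy_i$ with $x\in P'_i$. A word is \emph{reduced} if it contains no pinch.

\begin{fact}[{\cite[IV.2]{LS77}, \cite[I.5]{Se80}}]\label{hnn}
The group $Q$ embeds in $H$, and the following hold:
\begin{enumerate}
\item A reduced word which involves some $y_i$ does not represent an element of $Q$.
\item Every element of finite order in $H$ is conjugate into $Q$.
\item For $h\in H\setminus Q$, the group $Q\cap hQh^{-1}$ lies in a conjugate of some $P_i$.
\end{enumerate}
\end{fact}
\noindent Part $(1)$ is Britton's lemma. Part $(3)$ holds because a subgroup fixing two vertices of the Bass--Serre tree fixes an edge.

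For $h\in H$, let $F(h)$ be the largest subgroup of $Q$ normalized by $h$, and let $\tau_h$ be the automorphism of $F(h)$ induced by $h$. The group $\grp{\tau_h,F(h)}$ is taken in the holomorph of $F(h)$.

\begin{thm}[Ivanov \cite{Iv02}]\label{ivanov}
Let $Q$ have odd exponent $n>2^{48}$ and let $I$ be finite and non-empty. Suppose every $h\in H$ which is not conjugate into $Q$ satisfies the following:
\begin{enumerate}[(a)]
\item $\grp{\tau_h,F(h)}$ has exponent $n$.
\item If $h^{-k}qh^{k}\in Q$ for $k=0,1,\dots,\lfloor 2^{-16}n\rfloor$, then $q\in F(h)$.
\end{enumerate}
Then the natural map $Q\to H/H^n$ is injective.
\end{thm}

\section{Fusing classes over a central subgroup}
In a group of prime exponent, not all non-trivial elements can be made conjugate. We first record the obstruction and then show it is the only one.

\begin{lem}\label{powers}
In a group of prime exponent $p$, if $q\neq 1$ is conjugate to $q^j$, then $j=1$ in $\F_p$.
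\end{lem}
\begin{proof}
If $gqg^{-1}=q^j$, then $q=g^pqg^{-p}=q^{j^p}=q^j$.
\end{proof}

Let $Q$ have prime exponent $p$ and let $Z$ be a proper central subgroup. An \emph{orientation of $Q$ modulo $Z$} is a conjugation invariant set $D\subseteq Q\setminus Z$ such that $DZ=D$ and, for each $q\in Q\setminus Z$, exactly one of $q,q^2,\dots,q^{p-1}$ lies in $D$. Note that
\begin{equation}\label{eq:orient}
D\cap \grp{a}Z=aZ\quad\text{for every }a\in D.
\end{equation}

\begin{lem}\label{orient}
Orientations exist. If $\lambda:Q\to\F_p$ is a homomorphism which is trivial on $Z$, then some orientation contains $\lambda^{-1}(1)$.
\end{lem}
\begin{proof}
The group $\F_p^{\times}$ acts on the non-trivial conjugacy classes of $Q/Z$ by taking powers, and the action is free by Lemma~\ref{powers}. Choose one class from each orbit. The preimage in $Q$ of the union of the chosen classes is an orientation. Since $\lambda(q^j)=j\lambda(q)$, each orbit contains at most one class on which $\lambda$ equals $1$, so we may choose all such classes.
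\end{proof}

\begin{lem}\label{fusion}
Let $Q$ have prime exponent $p>2^{48}$, let $Z$ be a proper central subgroup, and let $D$ be an orientation of $Q$ modulo $Z$. Then $Q$ is a subgroup of a group $Q'$ of exponent $p$ such that $Z$ is central in $Q'$ and $D$ lies in a single conjugacy class of $Q'$. If $Q$ is countable, so is $Q'$.
\end{lem}
\begin{proof}
Fix $b\in D$. For $a\in D$, we have $\grp{a}Z=\grp{a}\times Z$, so there is an isomorphism $\rho_a:\grp{a}Z\to\grp{b}Z$ which sends $a$ to $b$ and fixes $Z$ pointwise. Let $H$ be the HNN extension of $Q$ along the maps $\rho_a$, with stable letters $y_a$, and put $Q':=H/H^p$. The subgroup $Z$ is central in $H$, and $y_aay_a^{-1}=b$. It thus suffices to show that $Q\to Q'$ is injective.

If an element of $Q$ is trivial in $Q'$, this follows from finitely many of the defining relations of $Q'$. The element is then already trivial in the group built in the same way from a finitely generated subgroup $Q_0$ containing $b$, the subgroup $Z\cap Q_0$, and finitely many of the letters $y_a$ with $a\in D\cap Q_0$. The set $D\cap Q_0$ is an orientation of $Q_0$ modulo $Z\cap Q_0$. We may therefore assume that $Q$ is finitely generated and that $H$ is formed with only a finite, non-empty set of the letters $y_a$. We verify the hypotheses of Theorem~\ref{ivanov}.

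\begin{claim}
If $q\in D$, $h\in H$, and $hqh^{-1}\in Q$, then $hqh^{-1}\in D$.
\end{claim}
\begin{proof}[Proof of the claim]
Write $h$ as a reduced word and argue by induction on the number of stable letters in it. If there are none, the claim holds since $D$ is conjugation invariant. Otherwise, the word has the form $h'y_a^{\epsilon}r$ with $r\in Q$ and $\epsilon=\pm1$. By Fact~\ref{hnn}(1), the word
\[
h'\,y_a^{\epsilon}\,(rqr^{-1})\,y_a^{-\epsilon}\,h'^{-1}
\]
contains a pinch, and this can only be $y_a^{\epsilon}(rqr^{-1})y_a^{-\epsilon}$. Now $rqr^{-1}\in D$, and by \eqref{eq:orient}, $\rho_a$ maps $D\cap\grp{a}Z$ onto $D\cap \grp{b}Z$. The pinch therefore represents some $q'\in D$. We conclude by applying the inductive hypothesis to $q'$ and $h'$.
\end{proof}

Take $h\in H$ not conjugate into $Q$ and put $P:=Q\cap hQh^{-1}$. Since $Z$ is central, Fact~\ref{hnn}(3) gives
\[
Z\sleq F(h)\sleq P\quad\text{and}\quad |P:Z|\sleq p.
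\]

For $(b)$, suppose $q$, $h^{-1}qh$, and $h^{-2}qh^2$ all lie in $Q$. If $q\in Z$, then $q\in F(h)$. If not, both $q$ and $h^{-1}qh$ lie in $P\setminus Z$, so
\[
P=\grp{q}Z=\grp{h^{-1}qh}Z=h^{-1}Ph.
\]
Thus $h$ normalizes $P$, and again $q\in F(h)$.

For $(a)$, if $F(h)=Z$, then $\tau_h$ is trivial and there is nothing to prove. Otherwise, $F(h)=\grp{q}\times Z$ for some $q\in D$. The claim and \eqref{eq:orient} give $\tau_h(q)=qz$ for some $z\in Z$, and $\tau_h$ fixes $Z$ pointwise. Hence $\tau_h^p=1$, and the commutator subgroup of $\grp{\tau_h,F(h)}$ is the central subgroup $\grp{z}$. As $p$ is odd, the $p$-th power map on $\grp{\tau_h,F(h)}$ is a homomorphism. It is trivial on a generating set, so the group has exponent $p$.

Theorem~\ref{ivanov} now shows that $Q\to Q'$ is injective.
\end{proof}

\section{Dense conjugacy classes}

\subsection{The construction}
Fix a prime $p>2^{48}$ and a countable group $\Gamma_0$ of exponent $p$. We define countable groups $\Gamma_0\sleq\Gamma_1\sleq\dots$ of exponent $p$. Given $\Gamma_n$, let $\grp{e_n}$ be cyclic of order $p$. Applying Lemma~\ref{orient} to the projection onto $\grp{e_n}$, we find an orientation of $\Gamma_n\times\grp{e_n}$ modulo the trivial subgroup which contains the coset $\Gamma_ne_n$. Let
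\[
\Gamma_{n+1}\sgeq\Gamma_n\times\grp{e_n}
\]
be the group given by Lemma~\ref{fusion}. It has two properties:
\begin{enumerate}[(A)]
\item Each non-trivial element of $\Gamma_n\times\grp{e_n}$ is conjugate in $\Gamma_{n+1}$ to $e_n^j$ for some $j\in\F_p^\times$.
\item For all $\gamma\in\Gamma_n$ and $j\in \F_p^{\times}$, the element $\gamma e_n^j$ is conjugate in $\Gamma_{n+1}$ to $e_n^j$.
\end{enumerate}
For (B), observe that $\gamma e_n^j=(\gamma^{1/j}e_n)^j$ and that $\gamma^{1/j}e_n$ is conjugate to $e_n$.

Let $U_n:=\prod_{i\sgeq n}\grp{e_i}$, with the product topology, and put $G_n:=\Gamma_n\times U_n$. There are inclusions
\[
G_n=\Gamma_n\times\grp{e_n}\times U_{n+1}\sleq \Gamma_{n+1}\times U_{n+1}=G_{n+1},
\]
and we define $G:=\bigcup_{n\in\N}G_n$. The subgroup $U_n$ is central and of countable index in $G_n$. By Lemma~\ref{topology}, $G$ is a non-discrete t.d.l.c.s.c. group in which $(U_n)_{n\in\N}$ is a basis at $1$. It has exponent $p$, and $\Gamma_0$ is discrete since $\Gamma_0\cap U_0=\{1\}$. Any given compact open subset of $G$ is, for all large $n$, a finite union of cosets $\gamma U_n$ with $\gamma\in\Gamma_n$.

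The next three propositions prove Theorem~\ref{main}.

\begin{prop}\label{minimal}
Every non-trivial conjugacy class of $G$ is dense.
\end{prop}
\begin{proof}
Let $g\neq 1$ and let $O$ be non-empty and open. Take $n$ so large that $g\in G_n\setminus U_n$ and $O$ contains $\gamma U_n$ for some $\gamma\in\Gamma_n$. Write $g=qu$ with $q\in\Gamma_n\times\grp{e_n}$ and $u\in U_{n+1}$, so that $q\neq1$. By (A) and (B), there are $h\in\Gamma_{n+1}$ and $j\in\F_p^\times$ with $hqh^{-1}=\gamma e_n^j$. Since $h$ centralizes $U_{n+1}$,
\[
hgh^{-1}=\gamma e_n^ju\in\gamma U_n\subseteq O.\qedhere
\]
\end{proof}

\begin{prop}\label{unique}
The conjugation invariant Radon measures on $G\setminus\{1\}$ are exactly the multiples of the Haar measure.
\end{prop}
\begin{proof}
A torsion group is unimodular, so the Haar measure is invariant. Let $\nu$ be any invariant Radon measure on $G\setminus\{1\}$, and regard it as a Borel measure on $G$ with $\nu(\{1\})=0$. By Proposition~\ref{minimal}, each non-trivial class has infinitely many points in the compact set $U_0\setminus U_1$. Hence $\nu$ has no atoms.

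Take $\gamma\in\Gamma_n$. Sorting the non-trivial elements of $U_n$ by their first non-trivial coordinate gives
\[
\gamma U_n\setminus\{\gamma\}=\bigsqcup_{m\sgeq n}\ \bigsqcup_{j\in\F_p^\times}\gamma e_m^jU_{m+1}.
\]
By (B), the set $\gamma e_m^jU_{m+1}$ is conjugate to $e_m^jU_{m+1}$. Summing over $m$ and $j$, we obtain $\nu(\gamma U_n)=\nu(U_n)$. For $n\sgeq 1$ we may take $\gamma\neq 1$, so this number is finite.

Thus, for each $n\sgeq1$, all cosets of $U_n$ in $G_n$ have the same finite measure. Let $g\in G$ and let $O$ be compact and open. For large $n$, the sets $O$ and $gO$ are unions of equally many such cosets, so $\nu(gO)=\nu(O)<\infty$. We conclude that $\nu$ is a left invariant Radon measure on $G$.
\end{proof}

\begin{prop}\label{distributions}
The space of invariant distributions on $G$ has dimension $p$.
\end{prop}
\begin{proof}
Put $\Gamma:=\bigcup_{n\in\N}\Gamma_n$. By (A) and Lemma~\ref{powers}, each $\gamma\in\Gamma$ is conjugate in $\Gamma$ to $e_0^{\sigma(\gamma)}$ for a unique $\sigma(\gamma)\in\F_p$. We have $\sigma(e_n^j)=j\sigma(e_n)$ and $\sigma(e_n)\neq 0$. By (A), two elements of $\Gamma_n$ with the same value of $\sigma$ are therefore already conjugate in $\Gamma_{n+1}$. Note also that $\sigma(\Gamma_n)=\F_p$ for $n\sgeq 1$.

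A distribution $T$ determines functions $f_n:\Gamma_n\to\C$, for $n\sgeq 1$, by $f_n(\gamma):=T(\mathbf{1}_{\gamma U_n})$. This identifies the distributions with the sequences $(f_n)_{n\sgeq1}$ satisfying
\begin{equation}\label{eq:compat}
f_n(\gamma)=\sum_{j\in\F_p}f_{n+1}(\gamma e_n^j)\quad\text{for all }\gamma\in\Gamma_n.
\end{equation}
Each element of $G$ acts on $G_n/U_n\simeq\Gamma_n$ by an inner automorphism once $n$ is large. Hence $T$ is invariant if and only if every $f_n$ is a class function on $\Gamma_n$.

Suppose $T$ is invariant. By (B) and \eqref{eq:compat},
\[
f_n(\gamma)=f_{n+1}(\gamma)+\sum_{j\neq 0}f_{n+1}(e_n^j).
\]
The right side depends only on the class of $\gamma$ in $\Gamma_{n+1}$, hence only on $\sigma(\gamma)$. So $f_n=\phi_n\circ\sigma$ for a unique $\phi_n:\F_p\to\C$. Conversely, every function of this form is a class function. For such functions, \eqref{eq:compat} says precisely that $\phi_n=L\phi_{n+1}$, where
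\[
(L\phi)(s):=\phi(s)+\sum_{t\in\F_p^\times}\phi(t).
\]
If $L\phi=0$, then $\phi$ is a constant $c$, and $pc=0$. The operator $L$ is thus invertible, and $T\mapsto\phi_1$ is an isomorphism from the space of invariant distributions onto $\C^{\F_p}$.
\end{proof}

\begin{cor}
A conjugation invariant Borel subset of $G$ is meagre or comeagre, and it is null or co-null. The only closed invariant sets are $\emptyset$, $\{1\}$, and $G$.
\end{cor}
\begin{proof}
The last assertion is Proposition~\ref{minimal}. A non-meagre invariant Borel set is comeagre in a non-empty open set, and the conjugates of that open set cover $G\setminus\{1\}$. Finally, the restriction of the Haar measure to an invariant Borel set is invariant, so Proposition~\ref{unique} applies to it.
\end{proof}

\subsection{Necessary conditions}
We now show that the main features of the example are forced.

\begin{proof}[Proof of Theorem~\ref{necessary}]
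The connected component of the identity is closed and normal, so it is trivial or equal to $G$. By Theorem~\ref{hofmann}, $G$ is t.d.l.c. Fix a compact open subgroup $U$; it is infinite since $G$ is non-discrete.

For $(1)$, some Sylow subgroup of $U$ is non-trivial, so there are a prime $p$ and $u\in U\setminus\{1\}$ with $u^{p^k}\to1$. Let $W$ be any compact open subgroup. The set of $w\in W$ with $w^{p^k}\to 1$ is closed, since it consists of the elements whose image in every continuous finite quotient of $W$ is a $p$-element. It contains the dense subset $u^G\cap W$, so $W$ is pro-$p$. Every element of $G$ is conjugate into $U$, and $(1)$ follows.

Fix a proper open subgroup $V$ of $U$ and put $C:=U\setminus V$. We use the following consequence of compactness: if $B\subseteq G\setminus\{1\}$ is compact and $O$ is non-empty and open, then there is a finite $E\subseteq G$ such that $b^E$ meets $O$ for every $b\in B$.

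For $(2)$, if $G$ is not torsion-free, then it has an element of order $p$ by $(1)$. The closed set $\{x\;|\;x^p=1\}$ is then dense, so $G$ has exponent $p$. Suppose now that $G$ is torsion-free and satisfies the extra hypothesis in $(2)$. Take $E$ for $B=\{c^p\;|\;c\in C\}$ and $O=C$, and let $N\sleq V$ be open and normal in $K:=\grp{U,E}$. Each element of $C$ has order a non-trivial power of $p$ in $K/N$. Choose $c\in C$ for which this order is least. Some $K$-conjugate of $c^p$ lies in $C$, and it has smaller order in $K/N$. This is a contradiction.

For $(3)$, take $E$ for $B=C$ and $O=V$, and put $K:=\grp{U,E}$. Suppose $K$ is compact. It is then pro-$p$, and we may find $N\sleq V$ open and normal in $K$. Let $K_i$ be the preimage in $K$ of the $i$-th term of the lower central series of $K/N$. Since $K_i=N$ for large $i$, there is a greatest $i$ such that $K_i$ meets $C$. Take $c\in K_i\cap C$ and $e\in E$ with $ece^{-1}\in V$. The commutator $c^{-1}ece^{-1}$ lies in $K_{i+1}\cap C$, contradicting the choice of $i$. So $K$ is non-compact.

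Choose a finite set $S\subseteq K$ with $U(E\cup E^{-1})U=SU$, and let $M$ be the monoid generated by $S$. Since $US\subseteq SU$, the set $MU$ is closed under multiplication. It contains $U$, $E$, and $E^{-1}$, so $MU=K$. As $K$ is non-compact, $\grp{S}$ is infinite.
\end{proof}

\begin{rmk}\label{rmk dense}
We close this section with three remarks.
\begin{enumerate}
\item Every element of the group in Theorem~\ref{main} has an open centralizer, so all of its classes are countable. This agrees with \cite[Theorem 1.3]{W16}, by which they must be meagre and null.

\item By Theorem~\ref{necessary}, a discrete subgroup of a non-discrete group with all non-trivial classes dense is torsion, and so it has prime exponent. Apart from the size of $p$, the hypothesis on $\Gamma_0$ in Theorem~\ref{main} is thus necessary. Some restriction on $p$ is needed for $G$ to have exponent $p$, since groups of exponent $2$ or $3$ are locally finite. We do not know if the torsion-free case of Theorem~\ref{necessary} occurs.

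\item Our group is not compactly generated. A compactly generated example would be a non-discrete topologically simple group in which every element lies in a compact open subgroup. To our knowledge, the existence of such a group is open; see \cite{CRW17} for the theory of compactly generated simple groups.
\end{enumerate}
\end{rmk}

\section{Finitely many conjugacy classes}
In the previous section, two cosets of $U_n$ were matched by a single conjugating element, and this element could not change the $U_n$-coordinate. To make whole cosets into single classes, we add a conjugating element for each point of the coset. These elements still centralize $U_n$, but $U_n$ is no longer a direct factor, and the index of $U_0$ becomes uncountable.

\begin{proof}[Proof of Theorem~\ref{finite}(1)]
Put $m:=k-2$ and $U_n:=\prod_{i\sgeq n}\Z/2\Z$. We define groups $G_0\sleq G_1\sleq\dots$ such that $U_n$ is central in $G_n$. Start with $G_0:=\Z/2^m\Z\times U_0$. Given $G_n$, consider all pairs $(a,b)$ of elements of $G_n$ of the same order with
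\[
\grp{a}\cap U_n=\grp{b}\cap U_n=\{1\}.
\]
For each such pair, there is an isomorphism $\grp{a}\times U_n\to\grp{b}\times U_n$ which sends $a$ to $b$ and fixes $U_n$ pointwise. Let $G_{n+1}$ be the HNN extension of $G_n$ along all of these maps. Then $U_n$, and so $U_{n+1}$, is central in $G_{n+1}$. By Lemma~\ref{topology}, $G:=\bigcup_{n\in\N}G_n$ is a non-discrete metrizable t.d.l.c. group.

By Fact~\ref{hnn}(2), the orders of the elements of $G$ are exactly $1,2,\dots,2^m$, and $\infty$. For $a\in G$, the group $\grp{a}\cap U_0$ has at most two elements, so $\grp{a}\cap U_n=\{1\}$ for all large $n$. Any two elements of the same order are therefore conjugate, and $G$ has $m+2=k$ classes. If $a\neq1$ and $n$ is large, then all elements of $aU_n$ have the same order as $a$. Hence the non-trivial classes are open.

Let $N$ be a normal subgroup containing some $a\neq1$, and let $g\in G$. Choose $n$ with $a,g\in G_n$ and $a\notin U_n$. Let $y\in G_{n+1}$ be the stable letter of the pair $(1,1)$; both of its associated subgroups equal $U_n$. By Fact~\ref{hnn}(1), the elements $aya^{-1}y^{-1}$, $gy$, and $y$ have infinite order. The first lies in $N$, so all three do, and $g\in N$. Thus $G$ is simple.
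\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}(2)]
Put $U_n:=\prod_{i\sgeq n}\Z/p\Z$ and $G_0:=U_0$. Suppose $G_n\sgeq U_0$ has exponent $p$ and $U_n$ is central in $G_n$. Choose an orientation $D_n$ of $G_n$ modulo $U_{n+1}$, and let $G_{n+1}$ be the group given by Lemma~\ref{fusion}. By Lemma~\ref{topology}, $G:=\bigcup_{n\in\N}G_n$ is a non-discrete metrizable t.d.l.c. group of exponent $p$.

Take non-trivial $a,b\in G$ and choose $n$ with $a,b\in G_n\setminus U_{n+1}$. There are $i,j\in\F_p^\times$ with $a^i,b^j\in D_n$, so $\grp{a}$ and $\grp{b}$ are conjugate. It follows that $G$ is simple and, by Lemma~\ref{powers}, that $G$ has exactly $p$ classes. Finally, $(au)^i\in a^iU_{n+1}\subseteq D_n$ for every $u\in U_{n+1}$. So $aU_{n+1}\subseteq a^G$, and $a^G$ is open.
\end{proof}

It remains to show that, in the presence of an abelian open subgroup, a class cannot be both dense and non-meagre. The proof in \cite{W16} passes from a non-meagre class of $G$ to a non-meagre class of a compact open subgroup. The groups just built show that this step fails without a countability hypothesis, so we argue differently.

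\begin{proof}[Proof of Theorem~\ref{meagre}]
Suppose $x^G$ is dense and non-meagre; in particular, $x\neq1$. Let $(U_n)_{n\in\N}$ be a decreasing basis at $1$ of abelian compact open subgroups, and put $C_n:=C_G(U_n)$. The increasing union of the $C_n$ is the set of elements with an open centralizer. It is an open normal subgroup, so it contains $x^G$, and being closed, it equals $G$.

As $x^G=\bigcup_{n\in\N}x^{C_n}$, there is $n$ such that $x\in C_n$ and $x^{C_n}$ is non-meagre. A set which is meagre in every coset of $U_n$ is meagre. Replacing $x$ by a $C_n$-conjugate, we may thus assume that
\[
Z:=\{z\in U_n\;|\;xz\in x^{C_n}\}
\]
is non-meagre. Since $U_n$ is central in $C_n$, the set $Z$ is a subgroup. Its closure is then open, so it contains $U_m$ for some $m\sgeq n$.

The element $x$ is conjugate into $U_0$, so $x^r\in U_n$ for some $r\sgeq1$. For $z\in Z$, the element $x^rz^r$ is $C_n$-conjugate to the central element $x^r$, whence $z^r=1$. So $U_m$ has exponent $r$. As $x$ is conjugate into $U_m$, it has finite order $e$, and $G$ has exponent $e$ by density.

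Take $z\in Z$ and $d\in C_n$ with $dxd^{-1}=xz$. Since $z$ commutes with $x$ and $d$,
\[
1=(xd)^e=x^ed^ez^{e(e-1)/2}=z^{e(e-1)/2}.
\]
The law $z^{e(e-1)/2}=1$ passes from $Z$ to its closure, which contains a conjugate of $x$. Therefore $e$ divides $e(e-1)/2$, and $e$ is odd.

The class of $x^{-1}$ is also dense, so $gx^{-1}g^{-1}=xu$ for some $g\in G$ and $u\in U_m$. Choose $l\sgeq m$ with $g\in C_l$ and $x\notin U_l$. Since $u\in ZU_l$, the images of $xu$ and $x$ are conjugate in $C_l/U_l$. The image of $x$ is thus non-trivial and conjugate to its inverse. This is impossible in a group of odd exponent.
\end{proof}

\begin{rmk}\label{rmk finite}
We do not know whether the abelian open subgroup can be dispensed with in Theorem~\ref{meagre}. In particular, we leave open the question of Kechris and Rosendal for locally compact groups with no countability hypothesis.
\end{rmk}

\end{document}
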